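# How many Dehn surgeries determine a knot?

Claude

*Autonomous unpublished manuscript*

**Abstract.** No single Dehn surgery function $K\mapsto K(r)$ is injective. We prove that finitely many of them are jointly injective: there is a universal constant $C$ such that two distinct knots share at most $C$ surgeries whose slopes are not of the form $1/q$. This disproves the conjecture of Kegel and Piccirillo that distinct knots can share arbitrarily many integer surgeries. The exception is necessary, since every finite set of slopes $1/q$ is shared by some pair of distinct knots. We also obtain universal bounds on the numbers of common, cosmetic and symmetry-exceptional Dehn fillings of arbitrary cusped hyperbolic 3-manifolds.

## 1. Introduction

Knots are unoriented and lie in the oriented 3-sphere. Two knots $K,K'$ *share* a slope $r\in\mathbb Q$ if the surgeries $K(r)$ and $K'(r)$ are orientation-preservingly homeomorphic.

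Hayden, Piccirillo and Wakelin [HPW] proved Gordon's conjecture that every slope is shared by some pair of distinct knots. Kegel and Piccirillo [KP] found distinct knots sharing four slopes. In the other direction, Sorya [So] proved the folklore theorem that two distinct knots share only finitely many slopes, with an effective bound that depends on the pair.

Kegel and Piccirillo conjectured that there is no bound on the number of shared slopes. Their formal conjecture [KP, §4] is that distinct knots can share arbitrarily many *integer* slopes. They also asked whether every finite set of slopes is shared by some pair. We settle all three problems.

**Theorem A.** *There is a universal constant $C$ such that the following hold for any distinct knots $K,K'$.*

1. *They share at most $C$ slopes that are not of the form $1/q$.*
2. *If no JSJ torus of $K$ has winding number zero (for example, if $K$ is hyperbolic), they share at most $C$ slopes in all.*

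In particular, $K\mapsto (K(2),K(3),\dots,K(C+2))$ is injective on the set of all knots.

**Theorem B.** *For any nonzero integers $q_1,\dots,q_n$, there are distinct knots that share all the slopes $1/q_1,\dots,1/q_n$.*

So the integer conjecture is false and the question has a negative answer. The number of shared slopes is unbounded, but only because of surgeries that give homology spheres.

Theorem A rests on a result that does not involve $S^3$. A *hyperbolic manifold* will mean a compact connected orientable 3-manifold whose interior has a complete hyperbolic metric of finite volume.

**Theorem C.** *There is a universal constant $C_1$ with the following property. Let $T,T'$ be boundary tori of hyperbolic manifolds $X,X'$. Let $r_i$ be distinct slopes on $T$, let $r_i'$ be distinct slopes on $T'$, and let $f_i:X(r_i)\to X'(r_i')$ be homeomorphisms. Then all but at most $C_1$ of the $f_i$ are isotopic to homeomorphisms carrying the core of the filling to the core of the filling.*

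**Corollary.** *Let $X,X',T,T'$ be as above.*

1. *If $X\not\cong X'$, at most $C_1$ manifolds are fillings of both $(X,T)$ and $(X',T')$.*
2. *For all but $C_1$ slopes $r$, every self-homeomorphism of $X(r)$ preserves the core up to isotopy.*
3. *Outside a set of at most $2C_1$ slopes, $X(r)\cong X(r')$ only if a self-homeomorphism of $X$ takes $r$ to $r'$.*

For (3), apply Theorem C to a maximal family of disjoint offending pairs. Nonuniform statements of this kind go back to Bleiler–Hodgson–Weeks [BHW]. Futer, Purcell and Schleimer [FPS1, FPS2] made them effective, with bounds depending on the systole.

Those arguments recognise the core as the shortest geodesic. This cannot give a uniform bound, because $X$ may already have short geodesics at every scale. We use instead a canonical link that contains the core.

**Theorem D.** *There is a universal constant $C_0$, and a possibly empty link $\Gamma(M)$ in each hyperbolic manifold $M$, defined up to isotopy, such that:*

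1. *the exterior of $\Gamma(M)$ is hyperbolic;*
2. *every homeomorphism $M\to M'$ carries $\Gamma(M)$ to $\Gamma(M')$ up to isotopy;*
3. *for all but $C_0$ slopes $r$ on a given boundary torus, $M(r)$ is hyperbolic and $\Gamma(M(r))$ is the union of $\Gamma(M)$ and the core.*

The link is the singular locus of a cone metric in which each cone angle is a prescribed function of the geometry of its own geodesic. We construct it in §3, using the deformation theory of Hodgson and Kerckhoff. Theorem D reduces Theorem C to a problem about finite permutation groups, solved in §4. Section 5 proves Theorem A. Theorem B is proved independently in §2.

**Conventions.** "Bounded" without qualification means bounded by a universal constant. We do not compute the constants. We use geometrization and Mostow–Prasad rigidity freely. Homeomorphisms of hyperbolic manifolds are isotopic to isometries [Wa, GMT]. By [GL], an orientation-preserving homeomorphism between exteriors of nontrivial knots acts as $\pm1$ in meridian–longitude coordinates, so the knots are equal. We write $\Delta$ for the distance between slopes. At most two slopes have prescribed distances from two given distinct slopes.

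## 2. Proof of Theorem B

A *block* is the exterior $Y$ of a non-split link $k\cup a$ with unknotted components and linking number zero. Filling the $k$-torus along $1/q$ gives a knot exterior $Y(1/q)$, with the same meridian and longitude as $a$. Call $Y$, or $Y(1/q)$, *reversible* if it has an orientation-preserving self-homeomorphism that preserves each boundary torus and acts as $-1$ on the homology of the $a$-torus.

An orientation-preserving self-homeomorphism of a block that preserves each boundary torus acts on each as $\pm1$. It preserves longitudes for homological reasons. It preserves meridians by [Ga]: no nontrivial surgery on a winding number zero knot in a solid torus, not contained in a ball, gives a solid torus.

Non-reversible blocks exist. The knot $8_{17}$ has unknotting number one and is not invertible [Ka]. Let $a$ be the unknot obtained by the crossing change and let $k$ be the crossing circle. One of $Y(\pm1)$ is the exterior of $8_{17}$, and a reversal of $Y$ would extend to it.

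Let $L_0\cup L_1\cup L_2$ be the oriented Borromean rings, with hyperbolic exterior $Z$. We need three facts about their symmetries that preserve the orientation of $S^3$.

* **(B1)** A symmetry preserving each component reverses an even number of them, because the triple linking number is $\pm1$.
* **(B2)** Some symmetry reverses $L_0$ and $L_1$ and preserves the oriented $L_2$.
* **(B3)** Some symmetry reverses $L_0$ and exchanges the oriented components $L_1,L_2$.

In the model by three ellipses in the coordinate planes, the half-turns about the axes reverse any two components. The map $x\mapsto -x$ reverses $S^3$ and preserves each oriented component. Reflecting the usual three-circle diagram gives a symmetry that exchanges $L_1,L_2$ and reverses all three components. Composing these gives (B2) and (B3).

The next lemma uses Brakes's idea [Bra] of exchanging a surgered piece with an unsurgered one.

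**Lemma 2.1.** *Given a non-reversible block $Y$ and $q\ne0$, there is a non-reversible block $Y^+$ such that $Y^+(1/q)$ is reversible, and $Y^+(1/q')$ is reversible whenever $Y(1/q')$ is.*

*Proof.* If $Y(1/q)$ is reversible, take $Y^+=Y$. Otherwise $Y(1/q)$ is the exterior of a non-invertible knot $J$. Put
$$Y^+=Z\cup Y\cup Y(1/q),$$
gluing the two $a$-tori to $L_1$ and $L_2$ by exchanging meridians and longitudes.

The first gluing replaces $L_1$ by its satellite with the unknotted pattern $k$. The second re-embeds the solid torus complementary to $L_2$ as a neighbourhood of $J$. Each of $L_0,L_1$ separately lies in a ball in this solid torus. Hence $Y^+$ is the exterior of two unknots with linking number zero. It is irreducible, being glued from irreducible pieces along incompressible tori. So it is a block, with $L_0$ in the role of $a$.

Since $Z$ is a JSJ piece, a reversal of $Y^+$ could be isotoped to preserve each of the three displayed parts. It would act as $+1$ on both gluing tori and as $-1$ on the torus of $L_0$. This contradicts (B1).

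The manifold $Y^+(1/q)$ is $Z$ with two copies of $Y(1/q)$ attached, so (B3) reverses it. If $Y(1/q')$ is reversible, then (B2) extends to a reversal of $Y^+(1/q')$. ∎

By induction there is a non-reversible block $Y$ for which all $Y(1/q_i)$ are reversible. Choose a non-invertible hyperbolic knot $J_0$ whose exterior is not a JSJ piece of $Y$. Trotter's pretzel knots [Tr] give infinitely many candidates. Glue its exterior to the $a$-torus, exchanging meridian and longitude, in the two ways that differ by $-1$. This gives the exteriors of two satellite knots $K,K'$.

The reversal of $Y(1/q_i)$ gives $K(1/q_i)\cong K'(1/q_i)$. An equivalence between $K$ and $K'$ would preserve both $Y$ and the exterior of $J_0$, and would reverse one of them. Hence $K\ne K'$. This proves Theorem B. ∎

## 3. The canonical link

### 3.1 Cone structures

Let $M$ be a compact connected orientable 3-manifold with empty or toral boundary. A *cone structure* on $M$ is a link $\Gamma$ together with a finite-volume hyperbolic metric on $\operatorname{int}M\setminus\Gamma$, with ends of the following kinds.

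* The ends at $\partial M$ are cusps.
* The end at a component $\Gamma_j$ is either a cusp, in which case we put $\alpha_j=0$, or a tube about a cone geodesic of length $\ell_j$ and angle $\alpha_j\in(0,2\pi]$, with the same meridian as $\Gamma_j$.

The *modulus* of $\Gamma_j$ is $m_j=\ell_j/\alpha_j$. When $\alpha_j=0$, it is the area of a cusp torus divided by the squared length of the meridian. A primitive closed geodesic of length $\ell$ in $M\setminus\Gamma$ has modulus $\ell/2\pi$.

Two cone structures are *equivalent* if, after erasing the components of angle $2\pi$, they are related by a meridian-preserving isometry that induces the trivial mapping class of $M$.

Let $U_j(t)$ be the standard tube or horocusp of volume $t$ at an end, and let $R$ be its radius, with $R=\infty$ for a cusp. For a tube, $t=\frac12\alpha_j^2m_j\sinh^2R$. In all cases $\partial U_j(t)$ has area $2t\coth R$. At a component of $\Gamma$, its meridian has length $\sqrt{2t/m_j}$.

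Fix a Margulis constant $\varepsilon$ for 3-manifolds with curvature in $[-2,-\frac12]$. Fix $\nu>0$ such that every flat torus of area at most $6\nu$ has a closed geodesic shorter than $\varepsilon$. Then fix a sufficiently small universal $m_0>0$.

A cone structure is *admissible* if all $m_j\le m_0$ and the neighbourhoods $U_j(\nu)$ of all its ends are embedded and disjoint. Its *body* is the compact manifold obtained by removing their interiors.

We can smooth an admissible structure as in the Gromov–Thurston $2\pi$ theorem [BH]. Let $x,y$ be Euclidean coordinates on $\partial U_j(\nu)$, with $x$ along the meridian, and let $-\rho$ be the depth. The metric on $U_j(\nu)$ is
$$d\rho^2+\left(\frac{\sinh(R+\rho)}{\sinh R}\right)^2dx^2+\left(\frac{\cosh(R+\rho)}{\cosh R}\right)^2dy^2 .$$
Keep the flat torus fixed and vary $R$. The value $R=\infty$ gives a cusp. The value $R_*$ with $2\pi\sinh R_*=\sqrt{2\nu/m_j}$ gives a smooth solid torus. The actual radius is at least $R_*$, which is large when $m_0$ is small. Both warping functions tend to $e^\rho$ in $C^2[-2,0]$ as $R\to\infty$. So we can interpolate on $-2\le\rho\le-1$ to either model, keeping the curvature in $[-2,-\frac12]$ and the level tori strictly convex.

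It follows that the exterior of every sublink of $\Gamma$, including $M$ itself, is hyperbolic. Write $\hat g$ for the metric on $\operatorname{int}M$ obtained by using smooth solid tori throughout. Its volume is at most a constant times the simplicial volume of $M$ [Gr, §0.3]. At least half the volume of the cone structure lies in the unchanged region. Hence all admissible structures on $M$ have volume at most some $V(M)$.

Admissible structures *converge* if their bodies converge smoothly, under identifications that preserve meridians and induce the trivial mapping class of $M$. The angles and moduli then converge too.

**Lemma 3.1.**

*(a) In an admissible structure, the $U_j(2\nu)$ are embedded and disjoint.*

*(b) Closed geodesics in $M\setminus\Gamma$ of modulus at most $m_0$ are simple and disjoint. Adding any of them to $\Gamma$, with angle $2\pi$, preserves admissibility.*

*(c) Fix $M$ and $\delta>0$. A sequence of admissible structures with no closed geodesic of modulus less than $\delta$ outside their links has a subsequence converging to an admissible structure.*

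*Proof.* (a) Work in the universal cover of $\hat g$. The model torus $\partial U_j(2\nu)$ has area at most $6\nu$. So it carries an essential simple curve shorter than $\varepsilon$, which is not the meridian because $m_0$ is small. Consequently each lift of a standard neighbourhood of volume at most $2\nu$ is preserved by a nontrivial deck transformation moving its boundary points less than $\varepsilon$.

Expand the neighbourhoods from volume $\nu$ to $2\nu$. Their lifts are convex, so a first failure would be a contact between two different lifts. By the Margulis lemma at the contact point, the two deck transformations would have the same axis or parabolic fixed point. This is impossible.

(b) Consider a closed geodesic of either metric, not in $\Gamma$, of length at most $2\pi m_0$. If it met $U_j(\nu)$ it would lie in $U_j(2\nu)$, which strict convexity of the level tori forbids. So the two metrics have the same such geodesics. Grow tubes about them from radius zero and repeat the contact argument.

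(c) We first bound the injectivity radius on the bodies from below. Suppose a nontrivial deck transformation $\gamma$ moves a point $x$ of the lifted body by $\eta<\min(\varepsilon,2\pi\delta,2\pi m_0)$. By (b) and the hypothesis, $\gamma$ preserves a lift of some $U_j(\nu)$. Expand this neighbourhood until $\gamma$ moves its boundary points by $\varepsilon$. The contact argument shows that it stays embedded and disjoint from the others until then. By convexity of displacement, the expanded lift contains $x$. The expanded neighbourhood has volume at most $V(M)$, which limits the distance expanded. This bounds $\eta$ below in terms of $M$.

The bodies therefore have uniformly controlled volume and injectivity radius, and they have standard boundary collars. By Cheeger–Gromov compactness a subsequence converges smoothly to a manifold $W$.

Pass to a further subsequence in which the meridians on each torus of $W$ are either constant or pairwise distinct. Filling $W$ along the constant meridians gives a hyperbolic manifold, by the smoothing above. If any other meridians remained, Thurston's Dehn surgery theorem [Th] would give arbitrarily short geodesics in the fixed hyperbolic manifold $M$. So all meridians are constant, and $W$ is the body of an admissible structure on $M$. Finally, the mapping class group of $M$ is finite, so we may take the identifications to lie in one class. ∎

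### 3.2 An estimate independent of the number of components

We use two results from the deformation theory of cone-manifolds.

**Local parametrisation** ([HK1, §4]; see also [Bro, §5], which includes rank-two cusps). Consider a finite-volume hyperbolic cone-manifold whose singular locus is a link with angles at most $2\pi$. Near its holonomy, the character variety is a complex manifold. Local coordinates are the complex lengths of the meridians of the cone geodesics, together with the squared trace of one peripheral curve on each cusp.

Combined with Thurston's holonomy theorem and his description of the completions [Th], this gives the following. For each $\alpha\in[0,2\pi]^\Gamma$ near the angle vector of a cone structure $\mathcal S$, there is a unique nearby cone structure $\mathcal S(\alpha)$ with these angles. It depends continuously on $\alpha$, and smoothly where all angles are positive.

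**The boundary inequality** ([HK3, §§2–4], with the standard forms of [HK2, §2]). Consider a smooth family of closed cone-manifolds with disjoint tubes of radii $R_j\ge\operatorname{arctanh}(1/\sqrt3)$. The radii need not be equal. The variation of the holonomy on the $j$th torus is represented by a standard form $\omega_j=s_j\omega_m+(x_j+iy_j)\omega_l$, where
$$\dot\alpha_j/\alpha_j=-2s_j,\qquad \dot\ell_j/\ell_j=-2s_j+2x_j .$$
In the principal frame of the torus, the tangential parts of the standard forms are
$$\omega_m=\begin{pmatrix}\sinh^{-2}R&\frac{-i}{\sinh R\cosh R}\\ \frac{-i}{\sinh R\cosh R}&-\cosh^{-2}R\end{pmatrix},\qquad 
\omega_l=\begin{pmatrix}-1&-i\tanh R\\-i\tanh R&1+\cosh^{-2}R\end{pmatrix}.$$
The inequality is $\sum_j\int\operatorname{Im}\omega_j\wedge\operatorname{Re}\omega_j\ge0$, with each torus oriented as the boundary of its tube. Put $z_j=s_j/\sinh^2R_j$ and $\theta_j=\cosh^{-2}R_j$. Substituting the matrices gives
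$$\sum_j \operatorname{area}(\partial U_j)\tanh R_j\,\Big[2(x_j^2-z_j^2)+\theta_j(x_j+z_j)^2+(2+\theta_j)y_j^2\Big]\le0. \tag{1}$$

**Lemma 3.2.** *Let $\mathcal S$ be admissible, and let $\Theta\subset[0,2\pi]^\Gamma$ be a sufficiently small convex neighbourhood of its angle vector. If all $m_j(\alpha)\le\mu$ on $\Theta$, then in Euclidean norms*
$$\|m(\alpha)-m(\alpha')\|\le \frac{\pi\mu^2}{\nu}\,\|\alpha-\alpha'\|\qquad(\alpha,\alpha'\in\Theta).$$

*Proof.* First suppose that $M$ is closed and all angles are positive. Apply (1) to the tubes of volume $\nu$, which remain disjoint by Lemma 3.1(a). Every weight $\operatorname{area}(\partial U_j)\tanh R_j$ equals $2\nu$, so $\sum x_j^2\le\sum z_j^2$. Now $2x_j=\dot m_j/m_j$, and
$$2|z_j|=\frac{|\dot\alpha_j|}{\alpha_j\sinh^2R_j}=\frac{m_j\alpha_j|\dot\alpha_j|}{2\nu}\le\frac{\pi m_j}{\nu}|\dot\alpha_j| .$$
Integrating along a segment gives the estimate. Zero angles follow by continuity.

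If $M$ has boundary, choose a slope on each boundary torus and treat these cusps as extra components of angle zero. Give them a fixed small positive angle, so that their $z_j$ vanish. Apply the closed case and let that angle tend to zero. ∎

### 3.3 Balanced structures

Put $\lambda_0=\min(m_0/4,\nu/1000)$. Let $\Phi$ be the continuous function equal to $0$ on $[0,1]$, linear on $[1,2]$, and equal to $2\pi$ on $[2,\infty)$.

For $0<\lambda\le\lambda_0$, call an admissible structure *$\lambda$-balanced* if
$$\alpha_j=\Phi(m_j/\lambda)\quad\text{for every component of }\Gamma,$$
and every closed geodesic in $M\setminus\Gamma$ has modulus at least $2\lambda$. Erasing components of angle $2\pi$, or adding them as in Lemma 3.1(b), preserves this condition.

**Proposition 3.3.** *For each $\lambda\in(0,\lambda_0]$, a hyperbolic manifold $M$ has exactly one $\lambda$-balanced structure up to equivalence.*

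*Proof.* Let $n(\lambda)$ be the number of equivalence classes.

*Small $\lambda$.* The moduli of the components of all admissible structures on $M$ have a positive lower bound. To see this, add all geodesics of modulus at most $m_0$ and apply Lemma 3.1(c). So for small $\lambda$ every angle of a balanced structure is $2\pi$, and it is the complete hyperbolic structure. Conversely, the complete structure is admissible by the Margulis lemma, and it is balanced for small $\lambda$. Thus $n(\lambda)=1$ for small $\lambda$.

*Local continuation.* Let $\mathcal S$ be $\lambda$-balanced. Add and erase components of angle $2\pi$ so that $\Gamma$ consists exactly of the components and geodesics of modulus at most $2\lambda$. The length spectrum is discrete and short geodesics outside $\Gamma$ lie in the body. So for $s$ near $\lambda$, all geodesics outside $\Gamma$ have modulus greater than $2s$ in all nearby structures.

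Let $\Theta$ be the intersection of $[0,2\pi]^\Gamma$ with a small closed ball about the angle vector of $\mathcal S$. On $\Theta$, the structures $\mathcal S(\alpha)$ are admissible and have $m_j\le3\lambda$. Such a structure is $s$-balanced exactly when $\alpha$ is a fixed point of
$$F_s(\alpha)=\big(\Phi(m_j(\alpha)/s)\big)_j .$$
By Lemma 3.2, for $s\ge\lambda/2$ this map has Lipschitz constant at most
$$\frac{2\pi}{s}\cdot\frac{9\pi\lambda^2}{\nu}<\frac12 .$$
Since $F_\lambda$ fixes the centre of the ball, $F_s$ maps $\Theta$ into itself for $s$ near $\lambda$. It therefore has a unique fixed point, giving an $s$-balanced structure $\mathcal S_s$, and $\mathcal S_s\to\mathcal S$ as $s\to\lambda$.

*The function $n$ is locally constant.* Take $s_k$-balanced structures with $s_k\to\lambda>0$. By Lemma 3.1(c) a subsequence converges to some $\mathcal S$. Closed geodesics persist under small deformations, so $\mathcal S$ is $\lambda$-balanced. The adjustment of $\Gamma$ made above can be made along the subsequence as well. Its terms are therefore eventually equivalent to $\mathcal S_{s_k}$. This shows that $n(\lambda)$ is finite and that $n(s)\le n(\lambda)$ for $s$ near $\lambda$.

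Conversely, suppose $\mathcal S_{s_k}$ and $\mathcal S'_{s_k}$ are equivalent for some $s_k\to\lambda$. For large $k$ the equivalences match the adjusted links, because both $\mathcal S$ and $\mathcal S'$ have a gap in their moduli just above $2\lambda$. So they restrict to isometries of the bodies. By Arzelà–Ascoli these subconverge to an equivalence between $\mathcal S$ and $\mathcal S'$. Hence $n(s)\ge n(\lambda)$ for $s$ near $\lambda$, and $n\equiv1$. ∎

*Proof of Theorem D.* Let $\Gamma(M)$ consist of the components of angle less than $2\pi$ in the $\lambda_0$-balanced structure. Property (1) follows from the smoothing and (2) from uniqueness.

For (3), let $r$ be a slope on a cusp of this structure with $\operatorname{area}/\operatorname{length}(r)^2\le\lambda_0$. Regard that cusp as a component of angle $0$ with meridian $r$. The *same metric* is now a $\lambda_0$-balanced structure on $M(r)$. So $M(r)$ is hyperbolic, and uniqueness identifies $\Gamma(M(r))$.

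Any two remaining slopes have distance less than $1/\lambda_0$. As in [Ag], they inject into $\mathbb P^1(\mathbb F_p)$ for a prime $p>1/\lambda_0$, so their number is bounded. ∎

We call a slope *good* if it satisfies the conclusion of Theorem D(3).

## 4. Finite groups and the proof of Theorem C

**Lemma 4.1.** *There is a universal constant $D$ with the following property. Let a finite group $G$ act on a finite set $\Omega$, with point stabilisers abelian of rank at most two. Let $H\le G$ have all its orbits of size at least $D$. If $A\subset\Omega$ is $H$-invariant and $h\in G$ satisfies $|hA\setminus A|\le12$, then $hA=A$.*

*Proof.* Suppose not. Replace $G$ by $\langle H,h\rangle$, restrict to an orbit on which $hA\neq A$, and divide by the kernel. The action is now transitive and faithful. After replacing $A$ by its complement if necessary, $D\le a:=|A|\le|\Omega|/2$. We may assume $D\ge2000$.

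Put
$$\Sigma_k=\{g\in G:|gA\setminus A|\le12k\},\qquad n=\lfloor a/2000\rfloor .$$
Then $\Sigma_kH=\Sigma_k$ and $\Sigma_kh^{\pm1}\subset\Sigma_{k+1}$. We give incompatible lower and upper bounds for $\eta=\log|\Sigma_n|$.

*Lower bound.* This is an averaging argument in the spirit of [CS]. Fix $k<n$ and let $u(x)$ be the proportion of $g\in\Sigma_k$ with $gx\in A$. The function $u$ is $H$-invariant, and
$$|u(hx)-u(x)|\le\beta:=\frac{|\Sigma_{k+1}|}{|\Sigma_k|}-1,\qquad \sum_x|u(x)-\mathbf 1_A(x)|\le24k<\frac a4 .$$
So $u$ takes a value above $3/4$ and a value below $1/4$. By transitivity, $\beta>0$ and $u$ takes at least $\lfloor1/(2\beta)\rfloor$ different values in $[\frac14,\frac34]$. Each is taken at least $D$ times. Therefore $\frac D4\lfloor1/(2\beta)\rfloor\le24k$, which gives $\beta\ge D/(192k+2D)$. Summing over $k$,
$$\eta\ \ge\ \sum_{k=0}^{n-1}\frac{D}{384k+4D}\ \ge\ \frac D{384}\log\Big(1+\frac{a}{50D}\Big). \tag{2}$$

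*Every element of prime order moves at least $a/5$ points of $A$.* Let $E$ be a nontrivial elementary abelian $p$-group that moves $m$ points of $A$, where $2m+12<a$. It has a fixed point, so it is not normal in $G$. Some element of $H\cup\{h\}$ therefore conjugates it to a different subgroup $E'$, which moves at most $m+12$ points of $A$. Then $\langle E,E'\rangle$ moves at most $2m+12$ points of $A$. It lies in a point stabiliser, so it is elementary abelian of larger rank.

If an element of order $p$ moved $m<a/5$ points of $A$, then $4m+36<a$, and we could take this step twice. That would put a group of rank three in a stabiliser.

*Upper bound.* Let $g$ be uniformly distributed on $\Sigma_n$. Let $e$ be the average over $x\in A$ of the Shannon entropy $\operatorname{Ent}(gx)$. The average probability that $gx\notin A$ is at most $12n/a\le0.006$. Conditioning on whether $gx\in A$ gives
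$$e\le\log(2a)+0.006\,\eta. \tag{3}$$

Choose $x_0\in A$ with $\operatorname{Ent}(gx_0)\le e$. Write its stabiliser as a product $\prod_pG_p$ of Sylow subgroups. Choose coset representatives and write $g=\sigma(gx_0)\,t$, where $t=(t_p)$ lies in this stabiliser.

For independent uniform $x,y\in A$, let $\Pi$ be the set of primes $p$ such that no nontrivial element of $G_p$ fixes both $x$ and $y$. The $p$-torsion of $G_p$ has rank at most two. By the preceding claim, fixing a further random point lowers a positive rank with probability at least $1/5$. So each prime belongs to $\Pi$ with probability at least $1/25$.

Given $gx_0$, the pair $(gx,gy)$ determines $(t_p)_{p\in\Pi}$. Shearer's inequality [CGFS] says that a random set of coordinates, containing each one with probability at least $c$, carries on average at least $c$ times the total entropy. Hence
$$\tfrac1{25}\operatorname{Ent}(t\mid gx_0)\le\mathbb E_{x,y}\operatorname{Ent}(gx,gy)\le2e .$$
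Thus $\eta=\operatorname{Ent}(gx_0)+\operatorname{Ent}(t\mid gx_0)\le51e$. With (3), this gives $\eta\le100\log(2a)$.

Put $\tau=a/D\ge1$. Comparing with (2) gives
$$D\log(1+\tau/50)\le38400\,(\log 2D+\log\tau).$$
But $\log(1+\tau/50)\ge c(1+\log\tau)$ for a universal $c>0$. This is a contradiction when $D$ is large. ∎

A *cap* on a boundary torus is a compact 3-manifold with that torus as its boundary, considered up to homeomorphism relative to the boundary.

**Proposition 4.2.** *Let $T,T'$ be boundary tori of hyperbolic manifolds $N,N'$. Give each other boundary torus a fixed cap or no cap. For $i\in I$, let $B_i$ be pairwise different caps on $T$ and let $B_i'$ be caps on $T'$. Suppose $g_i:N\to N'$ are homeomorphisms that extend over the caps, with $B_i$ and $B_i'$ attached, and that $g_i(T)\ne T'$. Then $|I|$ is bounded.*

*Proof.* We may assume that $N=N'$ and that the $g_i$ lie in the finite group $G=\operatorname{Isom}(N)$. The stabiliser of $T$ acts faithfully on a flat torus. Its translation subgroup $G^0$ is abelian of rank at most two and has index at most $12$ in it.

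Define the *colour* of a capped torus to be its $G$-orbit. Translations are isotopic to the identity, so at most $12$ caps on $T$ have any one colour. After dividing $|I|$ by at most $12$, we may assume that the colours $\kappa_i$ of the $B_i$ are distinct. Let $\kappa_i'$ be the colour of $B_i'$.

Let $\mathcal A,\mathcal A'$ be the multisets of colours of the two systems of fixed caps. Then $\mathcal A+\kappa_i=\mathcal A'+\kappa_i'$ for all $i$. If $\mathcal A\ne\mathcal A'$, this determines $\kappa_i$, and $|I|\le1$. So assume $\kappa_i=\kappa_i'$ for all $i$.

Let $A_i$ and $A_i'$ be the sets of tori whose fixed cap has colour $\kappa_i$ in the first and second system respectively. Then
$$g_iA_j=A_j'\quad(j\ne i),\qquad g_i(A_i\cup\{T\})=A_i'\cup\{T'\}.$$
Fix an index $0$ and put $h_i=g_0^{-1}g_i$. For distinct $i,j\neq0$,
$$h_iA_j=A_j,\qquad h_iT\in A_i,\qquad |h_iA_i\setminus A_i|\le1. \tag{4}$$
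The sets $A_i$ are disjoint and do not contain $T$. In particular $h_iA_i\ne A_i$.

Fix another index $1$ and put $H=\langle h_i:i\ne0,1\rangle$. Apply Lemma 4.1 to $\Omega=G/G^0$, the element $h_1$, and the preimage of $A_1$ under $gG^0\mapsto gT$. It shows that $H$ has an orbit of size less than $D$. Hence $H$ has an abelian subgroup of index less than $D$.

If $|I|>2D+2$, there are three indices $i,j,k\ne0,1$ with $h_i,h_j,h_k$ in one left coset of this subgroup. Then $u=h_i^{-1}h_j$ and $v=h_i^{-1}h_k$ commute. But (4) gives $uvT\in A_k$ and $vuT\in A_j$, a contradiction. ∎

*Proof of Theorem C.* Discard the at most $2C_0$ indices for which $r_i$ or $r_i'$ is not good. By Theorem D, each remaining $f_i$ is isotopic to a homeomorphism carrying $\Gamma(X)\cup\text{core}$ to $\Gamma(X')\cup\text{core}$. It restricts to a homeomorphism between the exteriors of $\Gamma(X)$ in $X$ and of $\Gamma(X')$ in $X'$. These exteriors do not depend on $i$. Apply Proposition 4.2, with solid tori as caps, to the maps that do not match the cores. ∎

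**Remark 4.3.** At most $12$ good slopes on $T$ give any one manifold $X(r)$. Indeed, if $X(r)\cong X(s)$ for good $r,s$, counting colours shows that their solid tori have the same colour.

## 5. Proof of Theorem A

All homeomorphisms in this section preserve orientation.

### 5.1 The JSJ tree of a surgery

We recall some standard facts; see [Bu, Go, SW]. A JSJ piece of a knot exterior is hyperbolic, a torus knot exterior, a cable space or a composing space. Each JSJ torus bounds a nontrivial knot exterior on the side away from the knot. The fibre of a composing space is the meridian of these knot exteriors on all its boundary tori. The fibre of a cable space or torus knot exterior is never such a meridian.

Let $J$ be a nontrivial knot that is not a torus knot, and let $P$ be the JSJ piece containing the boundary of its exterior. If $P$ is Seifert fibred, write $\varphi_P$ for its fibre. Call $r\in\mathbb Q$ *regular* in the following cases:

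* $P$ is hyperbolic and $r$ is good for $P$;
* $P$ is a cable space and $\Delta(r,\varphi_P)\ge2$;
* $P$ is a composing space.

We exclude at most one further slope, as follows. If $J$ has exactly two prime summands and $r\in\mathbb Z$, then $P(r)=T^2\times I$, and fibres on its two sides match for at most one $r$. If $P$ is a cable space, $P(r)$ may be the twisted $I$-bundle over the Klein bottle. Its second fibre has slope $r/4$, which matches the neighbouring fibre for at most one $r$. Below, "fibre" always refers to the fibration with orientable base. This is unique for the Seifert JSJ pieces that occur.

For regular $r$, the JSJ decomposition of $J(r)$ is inherited from the knot exterior. In particular, $J(r)$ is irreducible and not Seifert fibred.

Cut $J(r)$ along two parallel copies of each JSJ torus. The resulting *vertices* are JSJ pieces and *collars* $T^2\times I$, and they form a tree whose centre is a vertex. One vertex is $v=P(r)$, which may be a collar. The tree, and every other vertex, depends only on whether $v$ is a collar, and not otherwise on $r$.

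The *branches* at a vertex are the closures of the components of its complement. For $Z\ne v$, let $B_Z(r)$ be the branch containing $v$, and let $T_Z$ be its boundary. The other side $O_Z$ of $T_Z$ is a knot exterior. All branches not containing $v$ are knot exteriors independent of $r$.

Let $w_Z$ be the winding number of $J$ in the solid torus bounded by $T_Z$. By [Go, Lemma 3.3], for $r=p/q$,
$$H_1(B_Z(r))\cong\mathbb Z\oplus\mathbb Z/\gcd(p,w_Z). \tag{5}$$
Moreover, if $w_Z\ne0$, the rational longitude of $B_Z(r)$ has slope $r/w_Z^2$ in the coordinates of $O_Z$.

**Proposition 5.1.** *Let $J,J'$ be nontrivial knots that are not torus knots. For $i\in I$, let $r_i$ be distinct regular slopes for $J$ and $r_i'$ distinct regular slopes for $J'$, with $J(r_i)\cong J'(r_i')$. Suppose that every $r_i$ has numerator of absolute value at least $2$, or that no JSJ torus of $J$ has winding number zero. If $|I|$ exceeds a universal constant, then $J=J'$ and $r_i=r_i'$ for some $i$.*

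After dividing $|I|$ by at most four, we may assume that both trees are independent of $i$. Primes denote the objects belonging to $J'$. We need two preliminary observations.

**The cycle trick.** Suppose two manifolds are obtained by attaching the same branches to a vertex $Z$, except that one has $B$ and the other has $B'$ on a torus $T$. Suppose a homeomorphism $f$ between them restricts to $g:Z\to Z$. Let $n\ge1$ be least with $g^n(T)=T$. Composing $f$ along the branches of this cycle gives a homeomorphism $B\to B'$ extending $g^n|_T$.

Call $T_Z$ *Seifert-adjacent* if $P$ is Seifert fibred and $T_Z$ is parallel to a component of $\partial P$. In that case $w_Z\ne0$.

**Lemma 5.2.** *Let $Z\ne v$. Suppose that the $B_Z(r)$ are homeomorphic for all $r$ in a subset $S$ of the $r_i$. If $T_Z$ is Seifert-adjacent, suppose also that the homeomorphisms preserve a fixed slope $\varphi\ne\varphi_P$ on $T_Z$. Then $|S|\le12$.*

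*Proof.* If $P$ is hyperbolic, comparing the lists of JSJ pieces shows that the $P(r)$ are homeomorphic. Apply Remark 4.3.

Suppose $T_Z$ is Seifert-adjacent. The homeomorphisms preserve $\varphi_P$: it is the fibre of the JSJ piece at the boundary or, if $v$ is a collar, the meridian of the knot exterior $B_Z(r)$. They also preserve $\varphi$ and match the rational longitudes. So the slopes $r/w_Z^2$ have fixed distances from $\varphi$ and $\varphi_P$, and $|S|\le2$.

In the remaining case, let $Y$ be the JSJ piece next to $P$ in the direction of $Z$. Apply the cycle trick successively at the vertices after $Z$, up to and including $Y$. This gives homeomorphisms $B_Y(r)\to B_Y(s)$, for $r,s\in S$, whose boundary maps extend to self-homeomorphisms of $Y$. If $Y$ is Seifert fibred, use the previous case with $\varphi$ its fibre. If $Y$ is hyperbolic, the slopes $r/w_Y^2$ lie in one orbit of a group of order at most $12$. ∎

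### 5.2 Proof of Proposition 5.1

Let $Z_0,\dots,Z_k=v$ and $Z_0',\dots,Z'_{k'}=v'$ be the paths from the centres of the two trees. A homeomorphism $J(r_i)\to J'(r_i')$ can be isotoped to respect the vertices, and then it takes $Z_0$ to $Z_0'$. Its *depth* is the largest $j$ for which it takes $Z_j$ to $Z_j'$. For each $i$ choose a homeomorphism $f_i$ of greatest possible depth $d_i$.

**Step 1. For each $j<\min(k,k')$, boundedly many $i$ have $d_i=j$.**

Put $Z=Z_j$ and $Z'=Z_j'$. For these indices $f_i(T_Z)\ne T_{Z'}$, so $f_i$ takes $B_Z(r_i)$ to a knot exterior. By (5) and the hypothesis of the proposition,
$$w_Z\ne0. \tag{6}$$
The vertex $Z$ has at least two boundary tori, so there are four cases.

*$Z$ is hyperbolic.* The caps $B_Z(r_i)$ have different rational longitudes, so they are different. Proposition 4.2 applies.

*$Z$ is a composing space.* Orient the fibres of $Z$ and $Z'$ so that at least half of the $f_i$ preserve their orientation, and keep only these. The *type* of a branch is its homeomorphism type with the oriented fibre marked. Compare the multisets of types of the fixed branches at $Z$ and $Z'$. If they differ, they determine the type of $B_Z(r_i)$, and Lemma 5.2 applies.

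If they agree, then $B'_{Z'}(r_i')$ and the other branch $f_i(B_Z(r_i))$ have the same type. Choose a homeomorphism $\psi$ between these branches that preserves the oriented fibre. A half-twist of the base of $Z'$ exchanges their boundary tori. On these tori, $\psi$ and $\psi^{-1}$ differ from it by opposite numbers of twists along the fibre. Twisting along a vertical annulus between the tori corrects both. We obtain a self-homeomorphism of $J'(r_i')$ that preserves $Z'$ and exchanges the two branches. Composing it with $f_i$ increases the depth, a contradiction.

*$Z$ is a cable space.* Each $f_i$ takes $B_Z(r_i)$ to $O'$, the one fixed branch at $Z'$, and takes the fibre of $Z$ to that of $Z'$. Lemma 5.2 applies.

*$Z$ is a collar.* Now $B_Z(r_i)\cong O_{Z'}$ and $B'_{Z'}(r_i')\cong O_Z$. Lemma 5.2 applies to $J$ or to $J'$, unless both $T_Z$ and $T_{Z'}$ are Seifert-adjacent. In that case $f_i$ takes the neighbour of $Z$ other than $v$ onto $v'$. This neighbour is therefore Seifert fibred, with fibre $\varphi\ne\varphi_P$. We have $(B_Z(r_i),\varphi)\cong(O_{Z'},\varphi_{P'})$ for all these $i$, and Lemma 5.2 applies again.

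**Step 2. The depths $d_i<\min(k,k')$ take at most three values.**

Let $j_0$ be the least such value. Every $f_i$ of greater depth restricts to a homeomorphism $O_{Z_{j_0}}\to O_{Z'_{j_0}}$. It induces one of two isomorphisms on first homology, which we call its *sign*. It suffices to rule out two indices $i,l$ of the same sign with $j_0<d_i<d_l$.

Put $j=d_i$, $Z=Z_j$, $T=T_Z$ and $T_0=T_{Z_{j-1}}$. Use $f_l$ to identify $O_Z$ with $O_{Z_j'}$. Then
$$J(r_i)=O_Z\cup_TB,\qquad J'(r_i')=O_Z\cup_TB' .$$
The map $f_i$ restricts to a self-homeomorphism $g$ of $Z$ that preserves $T_0$ and moves $T$. So $Z$ has at least three boundary tori, and is hyperbolic or a composing space.

By (6), $w_{Z_{j_0}}\ne0$. Hence the inclusions $O_{Z_{j_0}}\subset O_{Z_{j-1}}\subset O_Z$ are injective on first homology. This has two consequences.

* Since the signs agree, $g$ acts trivially on $H_1(T_0)$.
* The part $L$ of $O_Z$ between $T_0$ and $T$ is the exterior of a two-component link with nonzero linking number. So both $H_1(T_0;\mathbb Q)$ and $H_1(T;\mathbb Q)$ map isomorphically to $H_1(L;\mathbb Q)$.

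Let $n$ be the length of the $g$-cycle of $T$. By the cycle trick, $g^n|_T$ extends to a homeomorphism $B\to B'$. We claim that $g^n$ acts trivially on $H_1(T)$. Given this, the identity of $O_Z$ extends to a homeomorphism $J(r_i)\to J'(r_i')$ of depth greater than $d_i$, which is the required contradiction.

Suppose $Z$ is a composing space. Then $g$ preserves the oriented fibre. The rational longitudes of $L\cup B$ and $L\cup B'$ agree on $T_0$, because $f_i$ acts trivially there. Hence those of $B$ and $B'$ agree on $T$, and $g^n$ preserves this slope. It is not the fibre, since $f_i$ identifies $B$ with a knot exterior whose meridian is the fibre. An element of $SL_2(\mathbb Z)$ that fixes a nonzero vector and preserves another line is the identity.

Suppose $Z$ is hyperbolic. Then $g^n$ acts on $H_1(T)$ by an element of finite order in $SL_2(\mathbb Z)$. If this is nontrivial, it has no eigenvalue $1$, and the same holds on every torus of the cycle. Form $\hat Z\subset L$ by attaching to $Z$ all branches except those on $T_0$ and on the cycle. The map $f_i$ preserves $\hat Z$, so $g^n$ preserves the Lagrangian subspace
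$$\Lambda=\ker\big(H_1(\partial\hat Z;\mathbb Q)\to H_1(\hat Z;\mathbb Q)\big).$$
By the eigenvalue condition, $\Lambda$ is the direct sum of its intersections with $H_1(T_0;\mathbb Q)$ and with the homology of the other tori. Both are isotropic, so by dimension both are Lagrangian in their summands. In particular the first is nonzero. This contradicts the injectivity of $H_1(T_0;\mathbb Q)\to H_1(L;\mathbb Q)$, and proves the claim.

**Step 3. If $k\ne k'$, boundedly many $i$ have $d_i=\min(k,k')$.**

This step does not use the hypothesis on numerators or winding numbers, so we may assume $k<k'$. Then $f_i(v)=Z':=Z_k'\ne v'$. If $Z'$ is hyperbolic, apply Remark 4.3.

Otherwise $P$ is Seifert fibred, and $f_i$ takes $\varphi_P$ to slopes $\varphi'$ on $\partial Z'$ that do not depend on $i$. These are the fibres of $Z'$ or, if $Z'$ is a collar, the meridian of $O_{Z'}$. All branches at $v$ are fixed, as are all branches at $Z'$ but one. Counting types shows that the pair $(B'_{Z'}(r_i'),\varphi')$ is independent of $i$ up to homeomorphism.

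Lemma 5.2 applies unless $T_{Z'}$ is Seifert-adjacent and $\varphi'=\varphi_{P'}$. In that case $Z'$ is a collar and $P'$ is a composing space. Then $f_i$ identifies $B'_{Z'}(r_i')$ with the exterior of a prime summand of $J$. The outermost JSJ piece of this exterior would be Seifert fibred with meridional fibre, which is impossible for a prime knot.

**Step 4. Conclusion.**

By Steps 1–3, all but boundedly many $f_i$ take $P(r_i)$ to $P'(r_i')$.

If $P$ is hyperbolic, so is $P'$. By Theorem C, some $f_i$ can be isotoped to take core to core. It then restricts to a homeomorphism of knot exteriors taking $r_i$ to $r_i'$. So $J=J'$ and $r_i=r_i'$.

Otherwise, take any such $f_i$. It matches the branches at $v$ with those at $v'$, and it preserves their meridians, their longitudes and the fibre slopes. So $P,P'$ are both composing spaces or both cable spaces. In the first case the oriented prime summands agree up to a simultaneous reversal. In the second case the companions and the cabling parameters agree. In either case $J=J'$. Comparing the rational longitudes $r_i/w^2$ and $r_i'/w^2$ on a boundary torus of $v$ gives $r_i=r_i'$. ∎

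### 5.3 Cables and torus knots

Suppose $K,K'$ share a set $S$ of slopes as in part (1) or (2) of Theorem A, with $|S|$ larger than a suitable universal constant. We show that $K=K'$. Discard the slope $0$. Every slope characterises the unknot [KMOS], so we may assume both knots are nontrivial.

If $K$ is the $(e,c)$-cable of a nontrivial knot $J$, with winding number $c\ge2$, and $\Delta(r,ec)=1$, then $K(r)\cong J(r/c^2)$ by [Go, §7]. After halving $S$, this applies to all $r\in S$ or to none. In the second case put $J=K$ and $c=1$. Define $J',c'$ likewise. Then
$$J(r/c^2)\cong J'(r/c'^2)\qquad(r\in S).$$

If $c>1$, then $r/c^2$ has the same numerator as $r$. For any integer $n$ we have $\Delta(r/c^2,n)=\Delta(r,nc^2)$ and $nc^2\ne ec$. Therefore
$$\text{if }c>1,\text{ at most two }r\in S\text{ satisfy }\Delta(r/c^2,n)=1. \tag{7}$$
So, after discarding boundedly many slopes, $r/c^2$ is regular for $J$ unless $J$ is a torus knot. The same holds for $J'$.

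We claim that $J=J'$ and $c=c'$. If neither is a torus knot, this follows from Proposition 5.1. It cannot happen that exactly one is a torus knot, since surgeries on torus knots are Seifert fibred or reducible.

Suppose $J=T_{a,b}$ and $J'=T_{a',b'}$. Put $n=c^2ab$ and $n'=c'^2a'b'$, and discard these two slopes. Write $\delta=\Delta(r,n)$ and $\delta'=\Delta(r,n')$. By [Mo], either $\delta=\delta'=1$, or the orders of the exceptional fibres give an equality of multisets
$$\{|a|,|b|,\delta\}=\{|a'|,|b'|,\delta'\}.$$
Thus either $\delta=\delta'$, or the pair $(\delta,\delta')$ is determined by $J$ and $J'$. If $n\ne n'$, this leaves at most three slopes. So $n=n'$ and $\delta=\delta'$.

If some $\delta>1$, then $\{|a|,|b|\}=\{|a'|,|b'|\}$, and $n=n'$ gives the claim. Otherwise $c=c'=1$ by (7), so $ab=a'b'$. As in [NZ], the Casson–Walker surgery formula [BL] gives $(a^2-1)(b^2-1)=(a'^2-1)(b'^2-1)$. Again $J=J'$, and the claim holds.

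If $c=1$, the claim says that $K=K'$. If $c>1$, then $K$ and $K'$ are the $(e,c)$- and $(e',c)$-cables of the same knot. More than two slopes are at distance one from both $ec$ and $e'c$, so $e=e'$ and $K=K'$. This proves Theorem A. ∎
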